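\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{corollaryABC}[theoremABC]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
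\DeclareMathOperator{\loc}{loc}

\title[Homology 3-spheres with prescribed critical set]{Homology 3-spheres whose Chern-Simons function has prescribed critical set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a transversality theorem for products of Dehn twists acting on the $SL_2$ character variety of a surface. It implies that the character variety of any finitely presented perfect group is, up to finitely many non-degenerate points, the entire character variety of a hyperbolic homology 3-sphere. In particular, the critical set of the unperturbed $SU(2)$ Chern-Simons function can be made to consist of copies of any compact real algebraic set and finitely many non-degenerate points. Repetition is sometimes forced: a Morse-Bott critical set is null-cobordant in each dimension.
\end{abstract}
\maketitle

\section{Introduction}

This article takes up the global question behind the examples of Boden, Herald and Kirk \cite{BHK}: if $M$ is a homology 3-sphere, what can the {\em whole} critical set of the $SU(2)$ Chern-Simons function
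$$c_M\colon \mathcal B^*\to\RR/\ZZ$$
look like? We answer it up to repeated components and finitely many non-degenerate points. The main tool is a way of making $c_M$ Morse, either everywhere or away from a prescribed set, by changing the gluing map of a Heegaard splitting.

\medskip

The critical points of $c_M$ form the compact space $\chi^*(M)$ of conjugacy classes of irreducible representations $\rho\colon\pi_1(M)\to SU(2)$. The kernel of the Hessian at $[\rho]$ is the {\em Zariski tangent space} $H^1(M;\ad\rho)$. We call a representation into $SU(2)$, $SO(3)$ or their complexifications {\em non-degenerate} if this group vanishes. The function $c_M$ is {\em Morse-Bott} if each component of $\chi^*(M)$ is a smooth manifold whose tangent spaces are the Zariski tangent spaces.

Seifert-fibered homology spheres have Morse-Bott Chern-Simons functions \cite{FS}. Answering a question of Ruberman, the paper \cite{BHK} exhibits two graph manifolds which do not: one has a degenerate isolated critical point, and the other has a critical component which is not a manifold. Holonomy perturbations \cite{Taubes} remove such degeneracies, but the perturbed critical points are no longer flat connections.

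Write $\tau_c$ for the Dehn twist about a curve $c$. We say that a statement holds when $n_1,\dots,n_k$ are {\em successively sufficiently divisible} if there are positive integers $m_1$, $m_2(n_1)$, \dots, $m_k(n_1,\dots,n_{k-1})$ such that it holds whenever each $n_i$ is a positive multiple of $m_i$.

\begin{theoremABC}\label{main}\hfill
\begin{enumerate}
\item Let $\Sigma$ be a Heegaard surface of genus at least $120$ in a homology 3-sphere. There are separating curves $c_1,\dots,c_k$ on $\Sigma$ with the following property. If $n_1,\dots,n_k$ are successively sufficiently divisible, then regluing by $\tau_{c_k}^{n_k}\cdots\tau_{c_1}^{n_1}$ gives a homology 3-sphere all of whose $SL_2(\CC)$ representations are non-degenerate. In particular, its Chern-Simons function is Morse.
\item For every finitely presented perfect group $\Gamma$ there are a hyperbolic homology 3-sphere $M$ and an epimorphism $\pi_1(M)\to\Gamma$ such that all but finitely many conjugacy classes of representations $\pi_1(M)\to PSL_2(\CC)$ factor through $\Gamma$. The exceptions are non-degenerate, and $H^1(\Gamma;\ad\rho)\cong H^1(M;\ad\rho)$ for every $\rho\colon\Gamma\to SO(3)$.
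\item Let $V$ be a compact real algebraic set, or more generally a compact open subset of a real algebraic set. There is a hyperbolic homology 3-sphere $M$ and an integer $m\geq 1$ such that $\chi^*(M)$ is the disjoint union of $m$ homeomorphic copies of $V$ and finitely many non-degenerate points. If $V$ is a closed smooth manifold, one can arrange that $c_M$ is Morse-Bott and that the copies are diffeomorphic to $V$.
\item If $M$ is any homology 3-sphere for which $c_M$ is Morse-Bott, then for each $d$ the union of the $d$-dimensional components of $\chi^*(M)$ bounds a compact manifold.
\end{enumerate}
\end{theoremABC}

\begin{corollaryABC}
For every closed connected manifold $V$ of positive dimension, some hyperbolic homology 3-sphere has a Morse-Bott Chern-Simons function whose critical set consists of copies of $V$ (at least one) and isolated points. If $V$ is not null-cobordant, for instance if $V=\RR\PP^2$, the number of copies is always even.
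\end{corollaryABC}

Kapovich and Millson \cite{KM} proved universality theorems for germs and open subsets of representation varieties of 3-manifold groups, and asked about homology spheres \cite[Question 8.2]{KM}. Parts (2) and (3) answer the global, topological form of this question. The difficulty lies in the representations that one did not put in: a construction which produces a desired component normally creates many others about which nothing is known.

The closest precedent for Part (1) is due to March\'e and Maurin \cite{MaMa}. For a 3-manifold with torus boundary whose character variety is reduced and satisfies two further hypotheses, they show that all but finitely many Dehn fillings have finite reduced character variety. Like them we use heights, but we need no hypothesis on the initial character variety. Our transversality theorem is modelled on Kleiman's theorem on general translates \cite{Kleiman}. Spanning properties of trace functions were used to prove ergodicity by Goldman and Xia \cite{GX} and, for separating curves at generic points, by Funar and March\'e \cite{FuM}. The groups in Part (3) are perfect variants of the Coxeter groups of \cite{KM}.

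\section{The character variety of a surface and the traces of separating curves}\label{span}

In this section and the next, varieties are taken over $\Qb$ and identified with their $\Qb$-points. Let $\Sigma$ be a closed oriented surface of genus $g\ge 3$, let $\pi=\pi_1(\Sigma)$, and let $\fg=sl_2$. The irreducible $SL_2$ characters of $\pi$ form a smooth variety $X$ of dimension $6g-6$. Both $X$ and the action of each mapping class on it are defined over $\QQ$. A tangent vector $v\in T_{[\rho]}X=H^1(\Sigma;\ad\rho)$ is represented by a deformation $\rho_\ep\colon\pi\to SL_2(\Qb[\ep])$, where $\ep^2=0$. The cup product makes $X$ symplectic.

Let $\tr_c$ be the trace function of a simple closed curve $c$, and $\xi_c$ its Hamiltonian vector field. If $c$ separates, $\pi$ is an amalgamated product over $\langle c\rangle$. To {\em bend} $\rho$ by an element commuting with $\rho(c)$ is to conjugate one of the two factors by that element. The twist $\tau_c$ bends by $\rho(c)$, and up to a nonzero constant $\xi_c$ is the infinitesimal bending by the traceless part of $\rho(c)$ \cite{Goldman}.

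Fix a normal subgroup $N\subset\pi$, and put
\begin{align*}
U&=\{[\rho]\in X\mid \rho(\pi)\text{ is not solvable and }\rho(N)\not\subset\{\pm1\}\},\\
\cC&=\{\text{essential simple closed curves which lie in }[N,N]\}.
\end{align*}
The set $U$ is Zariski open, since solvable subgroups of $SL_2$ have bounded derived length. The curves in $\cC$ are null-homologous, hence separating. A twist about a simple closed curve in $N$ acts trivially on $\pi/N$, so it preserves $N$, $U$ and $\cC$.

A {\em standard system} is the image, under an orientation-preserving based homeomorphism, of the usual generators $(a_1,b_1),\dots,(a_g,b_g)$ with $\prod[a_i,b_i]=1$, where $[a,b]=aba^{-1}b^{-1}$. We call its pairs {\em handles} and its subsequences {\em rows}.

\begin{proposition}\label{spanning}
If $N$ contains a row of $120$ handles, there are finitely many curves in $\cC$ whose Hamiltonian vector fields span $T_xX$ at every $x\in U$.
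\end{proposition}

The rest of this section proves the proposition. Since $U$ is Noetherian, it is enough to fix $[\rho]\in U$ and show that a tangent vector annihilated by all $d\tr_c$, $c\in\cC$, is zero.

Every row is the initial segment of a standard system, and cyclic permutations of a standard system are standard. An automorphism of the free group on some consecutive handles which fixes the product of their commutators is induced by a homeomorphism, by the Dehn-Nielsen-Baer theorem. We call it a {\em move}; it takes rows to rows. For adjacent handles $\bt=(a,b)$ and $\bt'=(a',b')$, with commutators $z$ and $z'$, direct multiplication shows that the following are moves:
\begin{itemize}
\item[(M0)] $\bt\ \mapsto\ (ab,b)$ \ or \ $(a,ba)$;
\item[(M1)] $\bt,\bt'\ \mapsto\ \bt',\ z'^{-1}\bt z'$ \ or \ $z\bt'z^{-1},\ \bt$;
\item[(M2)] $\bt,\bt'\ \mapsto\ (aa',\beta),\ (\beta a'\beta^{-1},b'\beta^{-1})$, \ where $\beta=a'^{-1}ba'$;
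\item[(M3)] $\bt,\bt'\ \mapsto\ (a',a'^{-1}za'b'),\ a'^{-1}\bt a'$.
\end{itemize}
By (M1), two handles can pass each other with either one left unchanged.

For $S\subset\pi$, let $\cA(S)\subset\End(\fg)$ be the unital algebra generated by $\Ad\rho(S)$. Its dimension lies between $1$ and $9$. Let $\overline S$ be the subgroup of all $\gamma\in\pi$ with $\Ad\rho(\gamma)\in\cA(S)$. Call $S$ {\em full} if $\cA(S)=\End(\fg)$. A non-solvable subgroup of $PSL_2$ is Zariski dense or icosahedral. Hence every normal subgroup of $\pi$ on which $\Ad\rho$ is nontrivial is full.

\begin{lemma}\label{dup}
Let $E$ be a row of at least $18$ handles which is not contained in a subgroup $R\subset\pi$. Moves change $E$ into a row whose last handle is not contained in $R$, and whose other handles generate $\cA(E)$.
\end{lemma}

\begin{proof}
Mark at most $8$ handles which generate $\cA(E)$, and also one handle not contained in $R$. Let $\bt=(a,b)$ be the last marked handle not contained in $R$. Using (M1), and leaving the marked handles unchanged, bring all unmarked handles directly behind $\bt$. Call them $\bs_1,\dots,\bs_m$; here $m\geq 9$.

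If some $\bs_i$ is not contained in $R$, move the last such handle to the end of the row, leaving the others unchanged. This conjugates it by an element of $R$, and we are done.

Otherwise, a dimension count gives an $i$ with $\bs_i\subset\overline{\bs_{i+1}\cup\dots\cup\bs_m}$. Bring $\bs_i=(a',b')$, unchanged, directly behind $\bt$; the handles it passes remain in $R$. Use (M0) to arrange $b\notin R$, and apply (M2) to $\bt,\bs_i$. The second new handle contains $b'\beta^{-1}\notin R$. The remaining handles still generate $\cA(E)$, because $a$ and $b$ can be recovered from $(aa',\beta)$ and $a'$. Move the second new handle to the end as before.
\end{proof}

\step{Step 1: $N$ contains a full row of $120$ handles.}
Among rows of $120$ handles in $N$, choose $E$ with $\dim\cA(E)$ maximal.

Suppose that $\Ad\rho$ is trivial on $E$. Take a handle $(a,b)$ of $E$, and $w\in N$ with $\Ad\rho(w)\neq1$. Modulo the normal closure of $a$, the group $\pi$ is the free product of $\langle b\rangle$ and the group of a closed surface of genus $g-1$. Let $w'$ be the image of $w$ in the second factor. Dragging one foot of the handle around $w'$ gives a homeomorphism which, modulo $a$, fixes the second factor and sends $b$ to $bw'$. Since $a,b\in N\cap\ker\Ad\rho$, the image of $E$ is a row in $N$ on which $\Ad\rho$ is nontrivial. This contradicts maximality.

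Thus the normal closure of $E$ is full. If $E$ is not full, then $\Ad\rho(\pi)$ does not normalize $\cA(E)$. Complete $E$ to a standard system. After (M0), some later handle $(a',b')$ has the property that $\Ad\rho(a')$ does not normalize $\cA(E)$. Apply Lemma \ref{dup} with $R=a'\overline Ea'^{-1}$, and use (M3) to replace the last handle $\bt$ by $a'^{-1}\bt a'$. The result is a row in $N$ with a larger algebra, again a contradiction.

\step{Step 2: thirteen full rows.}
Write the row from Step 1 as $EE'$, with $E'$ empty. While $E'$ is not full, apply Lemma \ref{dup} to $E$ with $R=\overline{E'}$, and transfer the last handle of $E$ to $E'$. After at most $8$ transfers, both $E$ and $E'$ are full. Doing this twelve times leaves at least $24$ handles in $E$. We obtain a standard system
$$F_0\,E_1\,E_2\,E_3\,E_4\,F_1$$
in which $F_0$ is full, and each $E_i$ consists of three consecutive full rows contained in $N$. The row $F_1$ may be empty.

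\step{Step 3: commutators which span $\fg$.}
Say that a handle is {\em in} a row if it occurs in that row after some moves. We claim that there are three handles in each $E_i$ whose commutators have traceless parts spanning $\fg$.

Suppose that every handle in the first of the three full rows had $\Ad\rho$-trivial commutator. The commutator of the handle $(aa',\beta)$ in (M2) is $aba^{-1}a'^{-1}b^{-1}a'$, so the images of $b$ and $a'$ would commute. By (M0) the same would hold with $ba$ in place of $b$, or $a'b'$ in place of $a'$, or both. The row would then have abelian image, which is impossible. So some commutator has a nonzero traceless part.

The second full row does not preserve the line spanned by this vector. After (M0), the first entry $a'$ of one of its handles does not preserve it, and (M3) yields a second, independent vector. In the same way, the third full row does not preserve the plane spanned by the two vectors, and (M3) applied to one of the two handles yields a third.

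\step{Step 4: conclusion.}
Let $\rho_\ep$ represent a vector $v$ annihilated by all $d\tr_c$, $c\in\cC$. If $\bt,\bt'$ is a row in $N$ with commutators $z,z'$, then $z$, $z'$ and $zz'$ are represented by curves in $\cC$. The trace pairing of the traceless parts of $\rho_\ep(z)$ and $\rho_\ep(z')$ is therefore independent of $\ep$.

Permute the standard system cyclically into the form $E_2\,G\,E_1$. Step 3 gives bases $(e_i)$ and $(e'_j)$ of $\fg[\ep]$, coming from handles in $E_2$ and $E_1$. By (M0) and (M3), the pairings
$$\tr\big(\Ad\rho_\ep(\gamma)^{-1}(e_i)\, e_j'\big)$$
are independent of $\ep$ for $\gamma=1$, and for $\gamma=a'$ and $\gamma=a'b'$ whenever $(a',b')$ is a handle of $G$. So on the subgroup generated by $G$, the matrix of $\Ad\rho_\ep$ in the basis $(e_i)$ is independent of $\ep$. This says that $\ad v$ is a coboundary there, with coefficients in $\End(\fg)$. As $\ad\fg$ is an $SL_2$-invariant direct summand of $\End(\fg)$, the cocycle $v$ is a coboundary on $G=E_3E_4F_1F_0$.

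Using $E_4$ and $E_3$ instead, $v$ is a coboundary on $F_1F_0E_1E_2$. The two vectors of $\fg$ involved differ by a vector fixed by the full row $F_0$, so they are equal. Hence $v=0$, which proves Proposition \ref{spanning}.\qed

\section{Transversality for products of Dehn twists}

If $\Sigma$ bounds a handlebody $H$, the irreducible characters which extend over $H$ form a smooth closed Lagrangian subvariety of $X$, with tangent spaces $H^1(H;\ad\rho)$.

\begin{theorem}\label{bertini}
Take a finite list of curves in $\cC$ whose Hamiltonian vector fields span $T_xX$ at every $x\in U$. Let $c_1,\dots,c_k$ be this list repeated $(12g-12)^2$ times, and put $\varphi_n=\tau_{c_k}^{n_k}\cdots\tau_{c_1}^{n_1}$. Let $L_1,L_2$ be the Lagrangians of any two handlebodies. If $n_1,\dots,n_k$ are successively sufficiently divisible, then $\varphi_n(L_1)$ is transverse to $L_2$ at every point of $U$.
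\end{theorem}

Let $\PP$ be the projectivized tangent bundle of $U$, of dimension $12g-13$. Transversality fails exactly when $\varphi_n$ carries a point of $\PP\cap\PP(TL_1)$ into $\PP(TL_2)$. The idea is that a high power of a twist behaves like a general element of a two-parameter algebraic family, which we now describe.

Let $c\in\cC$, let $y=([\rho],[v])\in\PP$ be represented by $\rho_\ep$, and let $\lambda$ be an eigenvalue of $\rho(c)$. For $(t,s)\in\mathbb A^1\times\mathbb G_m$, define $\Psi_c(y,\lambda,t,s)$ by bending $\rho_\ep$ by the following element $\eta$.
\begin{itemize}
\item If $\lambda\neq\pm1$, then $\rho_\ep(c)$ is diagonalizable with eigenvalues $(\lambda(1+\alpha\ep))^{\pm1}$, where $\alpha=d\tr_c(v)/(\lambda-\lambda^{-1})$. Let $\eta$ have the same eigenvectors, and eigenvalues $(s(1+t\alpha\ep))^{\pm1}$.
\item If $\lambda=\pm1$, then $\lambda\rho_\ep(c)$ is unipotent. Let $\eta$ be its $t$-th power, a polynomial in $t$.
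\end{itemize}
On each of the loci $\lambda=1$, $\lambda=-1$ and $\lambda\neq\pm1$, the map $\Psi_c$ is a morphism wherever the bent representation lies in $U$. The definition and Goldman's description of $\xi_c$ give:
\begin{itemize}
\item[(a)] $\Psi_c(y,\lambda,n,\lambda^n)=\tau_c^ny$ for all $n\in\ZZ$. In particular $\Psi_c(y,\lambda,0,1)=y$.
\item[(b)] At $(t,s)=(0,1)$, the point $[\rho]$ moves with velocity a nonzero multiple of $\xi_c$ when $s$ varies (if $\lambda\ne\pm1$) or when $t$ varies (if $\lambda=\pm1$).
\item[(c)] If $\lambda\neq\pm1$, then $\Psi_c(y,\lambda,t,1)=([\rho],[v+t\kappa\, d\tr_c(v)\,\xi_c])$ with $\kappa=\kappa(\lambda)\neq0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{bertini}]
\ 

\step{Step 1: dimensions.}
Suppose the theorem fails. Then the set of $n_1$ for which the statement about $n_2,\dots,n_k$ fails meets every $m\NN$. So it belongs to an ultrafilter on $\NN$ which contains every $m\NN$. Continuing in this way, we attach such an ultrafilter to each tuple $(n_1,\dots,n_{i-1})$, so that transversality fails for almost all $n_1$, for almost all $n_2$, \dots, for almost all $n_k$. All assertions below are meant for almost all $n$ in this iterated sense. Choose points of $\PP$
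$$y_0(n)\in\PP(TL_1),\qquad y_i(n)=\tau_{c_i}^{n_i}y_{i-1}(n),\qquad y_k(n)\in\PP(TL_2).$$

Let $f$ be a function from $\NN^k$ to a variety. For fixed $n_1,\dots,n_j$, let $\loc_jf$ be the smallest closed set containing $f(n)$ for almost all $n_{j+1},\dots,n_k$. It exists by the Noetherian property, and it is irreducible because we use ultrafilters. Its dimension takes the same value $\dim_jf$ for almost all $n_1,\dots,n_j$. This is the transcendence degree of $f$ in an ultrapower of $\Qb$. So $\dim_j$ is subadditive on tuples, and is unchanged if we adjoin a function algebraic over $f$. Moreover
\begin{equation}\label{rel}
\dim_j(f,f')-\dim_jf\ \geq\ \dim_i(f,f')-\dim_if\qquad(j\leq i).
\end{equation}
Indeed, the left side is the dimension of the fibers of $\loc_j(f,f')\to\loc_jf$ on a dense open subset of the source, and $\loc_i(f,f')$ is a subvariety which meets that open subset.

Put $e_i=\dim_iy_i$. Once $n_i$ is fixed, $\tau_{c_i}^{n_i}$ is a fixed automorphism, so $e_i=\dim_iy_{i-1}$. Hence
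$$12g-13\geq e_0\geq e_1\geq\dots\geq e_k=0.$$

\step{Step 2: the exponents are nearly generic.}
Let $\lambda_i(n)$ be an eigenvalue of the holonomy of $y_{i-1}(n)$ around $c_i$. Put $u_i=(n_i,\lambda_i^{n_i})$ and $w_i=(u_i,\lambda_i)$. Then $\dim_{i-1}w_i\in\{1,2,3\}$. Set $r_i=1$ if $\dim_{i-1}w_i=1$, and $r_i=2$ otherwise. We claim that
\begin{equation}\label{drop}
\dim_{i-1}w_i-\dim_iw_i\geq r_i,\qquad\text{and}\qquad \dim_ju_i\leq r_i\ \text{ for all }j.
\end{equation}

Always $\dim_iw_i\leq1$, which settles the case $\dim_{i-1}w_i=3$.

If $\dim_{i-1}w_i=2$, there is a nontrivial relation $\sum p_{\mu\nu}(n_i)\lambda_i^{\mu+\nu n_i}=0$, with polynomials $p_{\mu\nu}$ depending only on $n_1,\dots,n_{i-1}$. For large $n_i$ the exponents are distinct, and the nonzero $p_{\mu\nu}$ do not vanish at $n_i$. This leaves finitely many values of $\lambda_i$, so $\dim_iw_i=0$.

If $\dim_{i-1}w_i=1$, then $\lambda_i$ and $\lambda_i^{n_i}$ are values of fixed algebraic functions at $n_i$. So they have bounded degree over $\QQ$, and logarithmic height $O(\log n_i)$. The height of $\lambda_i$ is therefore $O(n_i^{-1}\log n_i)$. By the theorems of Northcott and Kronecker, $\lambda_i$ is a root of unity depending only on $n_1,\dots,n_{i-1}$. Almost all $n_i$ are multiples of its order, so $u_i=(n_i,1)$. This proves \eqref{drop}.

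Since $\lambda_i$ is algebraic over $y_{i-1}$, \eqref{rel} and \eqref{drop} give
$$\dim_{i-1}(y_{i-1},u_i)=\dim_{i-1}(w_i,y_{i-1})\geq\dim_i(w_i,y_{i-1})+r_i\geq e_i+r_i.$$
A second application of \eqref{rel} gives, for $j<i$,
\begin{equation}\label{gen}
\dim_j(y_{i-1},u_i)\ \geq\ \dim_jy_{i-1}+r_i-(e_{i-1}-e_i).
\end{equation}
By (a) we have $y_{i-1}=\Psi_{c_i}(y_i,\lambda_i,-n_i,\lambda_i^{-n_i})$, and $\lambda_i$ is also algebraic over $y_i$. So the left side of \eqref{gen} is at most $\dim_jy_i+r_i$. Consequently
\begin{equation}\label{mono}
\dim_jy_i-e_i\ \text{ is a non-decreasing function of }i\geq j.
\end{equation}

\step{Step 3: an invariant subvariety.}
Cut the word into $12g-12$ blocks, each made of $12g-12$ repetitions of the list. As $e_i$ drops at most $12g-13$ times, there is a block $c_{j+1},\dots,c_{j'}$ with $e_j=\dots=e_{j'}=:e$. Fix $n_1,\dots,n_j$ for which all the preceding assertions hold, and put $Z_i=\loc_jy_i$.

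Let $j<i\leq j'$. By \eqref{gen}, the locus $\loc_j(y_{i-1},\lambda_i,u_i)$ is the product of $\loc_j(y_{i-1},\lambda_i)$ with $\mathbb A^1\times\mathbb G_m$ if $r_i=2$, or with $\mathbb A^1\times\{1\}$ if $r_i=1$. By (a), $Z_i$ is the closure of the image of this product under $\Psi_{c_i}$, and $Z_{i-1}\subset Z_i$.

We also need to know that, when $r_i=1$, the root of unity $\lambda_i$ does not depend on $n_{j+1},\dots,n_{i-1}$. The variety $\loc_{i-1}y_j\subset Z_j$ has dimension $e_{i-1}=e$, so it equals $Z_j$. Hence $\loc_{i-1}y_{i-1}$ is the image of $Z_j$ under a mapping class. It is therefore defined over any number field $K$ over which $Z_j$ is defined. The function $\tr_{c_i}$ is constant on it, so $\lambda_i+\lambda_i^{-1}\in K$. Only finitely many roots of unity have this property, and the ultrafilters select one of them. Thus $\tr_{c_i}$ is constant on $Z_{i-1}$ when $r_i=1$.

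The chain of irreducible sets $Z_j\subset\dots\subset Z_{j'}$ increases at most $12g-13$ times. So it is constant, equal to some $W$, throughout one repetition of the list. Let $c=c_i$ be a curve of this repetition. For general $y\in W$ and a suitable eigenvalue $\lambda$, the variety $W$ contains $\Psi_c(y,\lambda,t,1)$ for all $t$, wherever this is defined. If $r_i=2$ it likewise contains all $\Psi_c(y,\lambda,t,s)$. If $r_i=1$, then $\lambda$ is a constant root of unity. In both cases (a) shows that some positive power of $\tau_c$ preserves $W$.

\step{Step 4: $W$ is the projectivization of a symplectic bundle over a symplectic base.}
We use the following observation twice. Suppose that subspaces $S,S'$ together span a symplectic vector space, and that $S\subset Q\subset S'^\perp$. Then, by counting dimensions, $Q=S$ is a symplectic subspace with orthogonal complement $S'$.

Let $O\subset U$ be the image of $W$, and let $x$ be a smooth point of $O$. If $\tr_c$ is constant on $O$, then $\xi_c(x)$ is orthogonal to $T_xO$. If it is not constant, then $r_i=2$, and $\xi_c$ is tangent to $O$ by (b). The vectors $\xi_c(x)$ span $T_xX$, so $T_xO$ is symplectic. Write $\dim O=2d_1$. If $\tr_c$ is identically $2$ or $-2$ on $O$, then $\xi_c$ is both orthogonal and, by (b), tangent to $O$. So it vanishes on $O$.

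Let $\widetilde W\subset TX|_O$ be the cone over $W$. If $d\tr_c(v)$ vanishes identically on $\widetilde W$, then each fiber $\widetilde W_x$ is orthogonal to $\xi_c(x)$. If not, then $\tr_c$ is not identically $\pm2$ on $O$, by the previous paragraph. In that case (c) shows that $\widetilde W$ is invariant under adding multiples of $\xi_c$. By the observation, each $\widetilde W_x$ is the symplectic subspace spanned by the vectors $\xi_c(x)$ of the second kind. Its complement is spanned by those of the first kind. Both ranks are lower semicontinuous, so they are constant. If $2d_2=\dim\widetilde W_x$, then
$$\dim W=2d_1+2d_2-1.$$

\step{Step 5: the count.}
For $i>j$, almost all $n_i$ are so divisible that $\tau_{c_i}^{n_i}$ restricts to automorphisms of $W$ and $O$. Since $Z_j\subset W$, all the $y_i$ with $i\geq j$ lie in $W$. One of them, say $y_l$, has locus $W$ and so lies over the smooth part of $O$. Hence they all do.

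Let $L$ be a smooth Lagrangian. An irreducible subvariety of $W\cap\PP(TL)$ which meets the preimage of the smooth part of $O$ has dimension at most $d_1+d_2-1$. Indeed, its image in $O$ is isotropic, and its fibers lie in projectivizations of isotropic subspaces of the $\widetilde W_x$. Apply this to $Z_j$ with $L=\tau_{c_j}^{n_j}\cdots\tau_{c_1}^{n_1}L_1$, and to $\loc_jy_k$ with $L=L_2$. We get
$$e\leq d_1+d_2-1,\qquad \dim_jy_k\leq d_1+d_2-1.$$
But \eqref{mono} and $e_k=0$ give $\dim_jy_k\geq\dim_jy_l-e=\dim W-e\geq d_1+d_2$. This contradiction proves the theorem.
\end{proof}

\section{Proof of Parts (1) and (2)}

Let $H_1\cup_\Sigma H_2$ be a Heegaard splitting of a homology sphere, with Lagrangians $L_1,L_2$. For a mapping class $\varphi$, let $M_\varphi$ be obtained by replacing the meridians of $H_1$ by their images under $\varphi$. The irreducible characters of $M_\varphi$ form $\varphi(L_1)\cap L_2$. The Mayer-Vietoris sequence identifies $H^1(M_\varphi;\ad\rho)$ with the intersection of the two tangent spaces. The non-transverse intersections in $U$ form a variety over $\Qb$, which has no complex points if it has no algebraic ones.

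If $\varphi$ is a product of twists about separating curves, then $M_\varphi$ is again a homology sphere. Its trivial representation is non-degenerate, and all its other representations have non-solvable image. Its representations into $PSL_2(\CC)$ and $SO(3)$ lift uniquely to $SL_2(\CC)$ and $SU(2)$. Part (1) now follows from Proposition \ref{spanning} and Theorem \ref{bertini}, with $N=\pi$.

For Part (2) we first need a homology sphere with the right tangent spaces.

\begin{proposition}\label{start}
For every finitely presented perfect group $\Gamma$ there are a homology 3-sphere $M_0$ and an epimorphism $\pi_1(M_0)\to\Gamma$ which induces an isomorphism on $H^1(\,\cdot\,;\ad\rho)$ for every $\rho\colon\Gamma\to SO(3)$.
\end{proposition}

\begin{proof}
Let $B$ be an oriented 4-dimensional 2-handlebody built on a presentation of $\Gamma$ with generators $s_i$ and $m$ relators. Then $\pi_1(\partial B)\to\Gamma$ is onto. Let $R$ be $\ZZ$ or an orthogonal representation of $\Gamma$. The exact sequence
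$$H_2(B;R)\to H_2(B,\partial B;R)\to H_1(\partial B;R)\to H_1(B;R)\to0$$
shows that $H_1(\partial B;R)\cong H_1(\Gamma;R)$ whenever the intersection form on $H_2(B;R)$ is nonsingular.

The group $H_2(B;R)$ is contained in $R^m$. Its intersection form is the restriction of the form given by a matrix over $\ZZ\Gamma$ which does not depend on $R$, namely the chain-level duality map. Crossing changes and framing changes in the attaching link do not alter the underlying 2-complex. As in Wall's realization of forms \cite[Chapter 5]{Wall}, they add to this matrix any prescribed matrix $C+C^*+D$, where $C$ has entries in $\ZZ\Gamma$ and $D$ is diagonal and integral.

Since $H_2(B;\ZZ)$ is a direct summand of $\ZZ^m$, we may add a symmetric integer matrix which makes the integral form unimodular. Next add $\kappa\Delta$ times the identity matrix, where
$$\Delta=\sum_i(2-s_i-s_i^{-1}).$$
This does not change the integral form, so $M_0=\partial B$ is a homology sphere. Because $\Gamma$ is perfect, its nontrivial representations in $SO(3)$ have no fixed vectors, and they form a compact set. So the operators $\rho(\Delta)=\sum(1-\rho(s_i))^T(1-\rho(s_i))$ are uniformly positive definite. The forms we had before adding $\kappa\Delta$ are uniformly bounded. For large $\kappa$ all the twisted forms are therefore positive definite, and the proposition follows by duality.
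\end{proof}

Take a Heegaard splitting of $M_0$ which has been stabilized $120$ times, and let $N$ be the kernel of $\pi\to\pi_1(M_0)\to\Gamma$. The stabilizing handles form a row in $N$, so Proposition \ref{spanning} applies.

Let $\varphi$ be any product of twists about curves in $\cC$. It acts trivially on $\pi/[N,N]$. Hence $\pi\to\Gamma$ factors through $\pi_1(M_\varphi)$. If $\rho$ comes from $\Gamma$, then its lift to $SU(2)$ and all cocycles with values in $\ad\rho$ factor through $\pi/[N,N]$. So $\varphi$ fixes $[\rho]$ and acts trivially on $H^1(\Sigma;\ad\rho)$, and
$$H^1(M_\varphi;\ad\rho)=H^1(M_0;\ad\rho)=H^1(\Gamma;\ad\rho).$$

Now take $\varphi=\varphi_n\psi$, where $\psi$ is a fixed product of twists about curves in $\cC$, and $\varphi_n$ is given by Theorem \ref{bertini} for the Lagrangians $\psi(L_1)$ and $L_2$. A $PSL_2(\CC)$ representation of $\pi_1(M_\varphi)$ which does not factor through $\Gamma$ lifts to a point of $U$, so it is non-degenerate. Such representations are isolated points of the character variety, and are thus finite in number.

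\medskip

It remains to make $M_\varphi$ hyperbolic. Let $d$ be the distance in the curve graph of $\Sigma$, and let $D_i$ be the disk set of $H_i$. By Hempel's theorem \cite{Hempel} and geometrization, it suffices to arrange that $d(\varphi D_1,D_2)\geq3$.

Masur and Minsky showed that disk sets are uniformly quasiconvex \cite{MM04}. They also showed that a geodesic all of whose vertices cross a curve $c$ has uniformly bounded projection to the annulus about $c$ \cite[Theorem 3.1]{MM00}. So there is $R_0\geq4$ such that every disk set $D$ with $d(D,c)\geq R_0$ has bounded projection to that annulus. Let $D'$ be another such disk set, or a single curve. Since $\tau_c^n$ moves annular projections by about $|n|$, for large $|n|$ every geodesic from $\tau_c^nD$ to $D'$ has a vertex within distance $1$ of $c$. Hence
\begin{equation}\label{far}
d(\tau_c^nD,D')\geq d(D,c)-1\qquad\text{for all large }|n|.
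\end{equation}

Campisi and Rathbun \cite{CR} proved that, once a splitting has been stabilized, one can drill out a core of a handlebody to obtain a splitting of arbitrarily high distance. Applied to each side, this says that each of $D_1,D_2$ contains curves arbitrarily far from the other. Twists about these curves preserve $\cC$. So \eqref{far} shows that $\cC$ contains curves arbitrarily far from $D_1$, and also curves arbitrarily far from $D_2$.

Append to the list in Theorem \ref{bertini} a curve of $\cC$ at distance at least $R_0$ from $D_2$, so that $d(c_k,D_2)\geq R_0$. By \eqref{far}, we may take for $\psi$ a power of a twist about a curve of $\cC$ such that
$$d(\psi D_1,c_1)\geq R_0+\sum_{i<k}d(c_i,c_{i+1}).$$
Since $\tau_{c_i}$ fixes $c_i$, the triangle inequality shows that $\tau_{c_{k-1}}^{n_{k-1}}\cdots\tau_{c_1}^{n_1}\psi D_1$ is at distance at least $R_0$ from $c_k$. For large $n_k$, \eqref{far} gives $d(\varphi_n\psi D_1,D_2)\geq3$. This proves Part (2).\qed

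\section{Proof of Part (3)}

By Part (2), it is enough to find a finitely presented perfect group $\Gamma$ whose space $\chi^*(\Gamma)$ of conjugacy classes of nontrivial $SO(3)$ representations consists of copies of $V$, with the correct tangent spaces when $V$ is a manifold.

\step{Equations for $V$.}
We first arrange that
\begin{equation}\label{cube}
V=\{x\in[-1,1]^d\mid P(x)=0\}\subset(-1,1)^d,
\end{equation}
where $P$ is a tuple of integer polynomials, and that $T_xV=\ker dP_x$ in the smooth case.

Every real algebraic set is homeomorphic to one defined over a real number field \cite{PR}. Add a coordinate for a primitive element of the field, subject to its minimal polynomial. Then $V$ is a compact open subset of a real algebraic set $Z$ defined over $\QQ$.

For a closed manifold we use Nash's argument \cite{Nash} instead. Embed $V$ in Euclidean space. On a closed tubular neighborhood, let $f_0(x)$ be the vector from the nearest point of $V$ to $x$, and let $Q_0(x)$ be the orthogonal projection onto the normal space at that nearest point. Approximate $f_0,Q_0$ in $C^1$ by polynomial maps $f,Q$ with rational coefficients, with $Q$ symmetric. Let $Z$ be the set of pairs $(x,\Pi)$, with $\Pi$ a symmetric matrix, such that
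$$\Pi^2=\Pi,\qquad \Pi Q(x)=Q(x)\Pi,\qquad \Pi f(x)=0.$$
Near the graph of $Q_0$, the first two equations cut out the graph of the spectral projection of $Q(x)$ for the eigenvalues near $1$. Because of the spectral gap, their linearizations cut out its tangent spaces. On this graph $\Pi f$ is a section of the bundle $\operatorname{im}\Pi$, and is $C^1$-close to a section vanishing transversely along $V$. So $Z$ has a compact open subset diffeomorphic to $V$, with the correct tangent spaces.

In both cases, rescale so that $V$ lies in the open cube. Choose a rational polynomial $h$ with $|h|<1$ on $V$ and $|h|>1$ on the rest of the intersection of $Z$ with the closed cube. Adding the coordinate $h(x)$ and clearing denominators gives \eqref{cube}.

\step{Groups from graphs.}
Let $G$ be a finite connected graph with edges labelled $2$ or $3$. A {\em realization} of $G$ assigns to each vertex a line through the origin of $\RR^3$, so that the lines at the ends of an edge labelled $m$ meet at angle $\pi/m$. For each edge take a copy of $A_5$, and in it two involutions whose product has order $m$. Attach these involutions to the two ends of the edge. Let $\Gamma$ be the free product of the copies of $A_5$, modulo the identification of all involutions attached to the same vertex. This group is finitely presented and perfect.

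Since $A_5$ is simple and $G$ is connected, a nontrivial representation $\Gamma\to SO(3)$ is faithful on every copy of $A_5$. The axes of the involutions therefore form a realization. The faithful representations of $A_5$ form two free $SO(3)$-orbits, whose tangent spaces are the spaces of cocycles. These orbits finitely cover the single orbit of pairs of lines at angle $\pi/m$. It follows that the nontrivial representations of $\Gamma$ form a finite covering of the space of realizations, and that cocycles of $\Gamma$ correspond bijectively to solutions of the linearized angle conditions.

\step{The graph.}
Start with a triangle labelled $2$, realized by the three coordinate axes. Add two vertices at angle $\pi/3$ from the third axis, one orthogonal to the second axis and one orthogonal to the first. This graph has a single free $SO(3)$-orbit of realizations, and it is infinitesimally rigid. We normalize the two new lines to pass through $(\sqrt3,0,1)$ and $(0,\sqrt3,1)$.

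Identify the line through $(\sqrt3x,\sqrt3y,1)$ with the point $(x,y)$ of the affine plane. Represent projective lines by their poles, so that incidence becomes orthogonality. We now have vertices for $(0,0)$, $(1,0)$, $(0,1)$, the two axes of the plane and the line at infinity. Add $d$ vertices at angle $\pi/3$ from the third axis. They represent arbitrary points $(x_i,y_i)$ of the unit circle.

Suppose two vertices are distinct in every realization. A new vertex joined to both by edges labelled $2$ is uniquely determined, also to first order. So we can join distinct points, intersect distinct lines, and draw parallels. In particular we obtain the points $(x_i,0)$. Given $(a,0)$ and $(b,0)$, von Staudt's constructions are as follows.
\begin{itemize}
\item Construct $(a,1)$, and draw through it the parallel to the line joining $(0,1)$ to $(b,0)$. It meets the $x$-axis at $(a+b,0)$.
\item Construct $(0,b)$ with a parallel to the line joining $(1,0)$ to $(0,1)$. Draw through it the parallel to the line joining $(0,1)$ to $(a,0)$. It meets the $x$-axis at $(ab,0)$.
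\end{itemize}
No step degenerates for any real $a,b$. Write each component of $P$ as $P^+-P^-$, where $P^\pm$ have non-negative coefficients, and construct new vertices for the points $(P^\pm(x),0)$. The realizations of the graph so far, modulo $SO(3)$, form the torus $(S^1)^d$. Finally, identify the two vertices of each pair, and call the resulting graph $G$.

Then $\chi^*(\Gamma)$ is the part of a finite covering of the torus which lies over the set $P(x)=0$. By \eqref{cube}, this set consists of one copy of $V$ in each of the $2^d$ open cubes on which all $y_i\neq0$. On each cube $x$ is a coordinate system and the covering is trivial. So $\chi^*(\Gamma)$ is a finite disjoint union of copies of $V$, and $H^1(\Gamma;\ad\rho)\cong\ker dP_x$. This proves Part (3).\qed

\section{Proof of Part (4)}

Let $\mathcal X$ be the scheme over $\QQ$ of absolutely irreducible $SL_2$ characters of $\pi_1(M)$. Its tangent space at $[\rho]$ is $H^1(M;\ad\rho)$. We begin with an arithmetic observation of a kind familiar for Kleinian groups; compare \cite{MR,CRS}.

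\begin{lemma}\label{even}
Each closed point of $\mathcal X$ has an even number of real embeddings which give $SU(2)$ characters.
\end{lemma}

\begin{proof}
Let $K$ be the residue field of the point. The character comes from a homomorphism of $\pi_1(M)$ to the norm one group of a quaternion algebra over $K$. The real embeddings in question are those at which this algebra ramifies. The norm one group of a quaternion division algebra over a $p$-adic field is prosolvable, so it has no nontrivial perfect subgroup. Since $\pi_1(M)$ is perfect, the algebra ramifies at no finite place. By Hilbert reciprocity, the total number of ramified places is even.
\end{proof}

Suppose that $c_M$ is Morse-Bott, and let $V_d$ be the union of the $d$-dimensional components of $\chi^*(M)$. At a point of $V_d$, the scheme $\mathcal X$ has dimension at least $d$ and tangent space of dimension $d$, so it is smooth there. Let $\mathcal X_d\subset\mathcal X$ be the open subscheme which is smooth of dimension $d$. Then $V_d$ is the set of unitary points of $\mathcal X_d(\RR)$. Being a closed $d$-manifold, it is a union of components of $\mathcal X_d(\RR)$.

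The cycle map of Borel and Haefliger \cite[\S5]{BH} is a ring homomorphism $CH^*(\mathcal X_d)\to H^*(\mathcal X_d(\RR);\ZZ/2)$. It takes Chern classes to Stiefel-Whitney classes, and it takes a zero-cycle to the class dual to its real points. A monomial of degree $d$ in the Chern classes of the tangent bundle is represented by an integer combination of closed points of $\mathcal X_d$. The corresponding Stiefel-Whitney number of $V_d$ counts the unitary real points of this cycle modulo $2$, so it vanishes by Lemma \ref{even}. By Thom's theorem, $V_d$ bounds.\qed

\section{Further discussion}

The hypothesis on $V$ in Part (3) cannot be weakened. Indeed $\chi^*(M)$ is always a compact open subset of the real algebraic set of real $SL_2$ characters, since being unitary is an open condition on real irreducible characters.

Control of the entire critical set also has an algorithmic consequence.

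\begin{proposition}
No algorithm decides, from a triangulation of a homology 3-sphere $M$, whether every component of $\chi^*(M)$ is simply connected.
\end{proposition}

\begin{proof}
Let $G$ be a finitely presented group. Apply Part (3) to a closed 4-manifold with fundamental group $G$. We obtain a homology sphere $M$ such that some component of $\chi^*(M)$ has fundamental group $G$, and every other component is a point or has fundamental group $G$. Semi-algebraic sets can be triangulated effectively, and isomorphisms of finitely presented groups can be enumerated. So such an $M$ can be found by search. An algorithm as in the statement would then decide whether $G$ is trivial, contrary to the Adian-Rabin theorem.
\end{proof}

Two things are left uncontrolled by Theorem \ref{main}. One is the number of exceptional non-degenerate points. In particular, the theorem does not decide whether $\chi^*(M)$ can be empty when $M\neq S^3$. The other is the number of copies of $V$. We do not know whether the obstruction in Part (4) is the only one, that is, whether a single copy can be achieved for every null-cobordant manifold. By Part (2), this is now a question about finitely presented perfect groups alone.

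\begin{thebibliography}{BHK23}

\bibitem[BH61]{BH}
A. Borel and A. Haefliger.
\newblock La classe d'homologie fondamentale d'un espace analytique.
\newblock {\em Bull. Soc. Math. France}, 89:461--513, 1961.

\bibitem[BHK23]{BHK}
H.~U. Boden, C.~M. Herald, and P. Kirk.
\newblock Examples of homology 3-spheres whose Chern-Simons function is not Morse-Bott.
\newblock arXiv:2301.03676, 2023.

\bibitem[CR09]{CR}
M.~Moore Campisi and M. Rathbun.
\newblock High distance knots in closed 3-manifolds.
\newblock arXiv:0911.3675, 2009.

\bibitem[CRS17]{CRS}
T. Chinburg, A.~W. Reid, and M. Stover.
\newblock Azumaya algebras and canonical components.
\newblock arXiv:1706.00952, 2017.

\bibitem[FM13]{FuM}
L. Funar and J. March\'e.
\newblock The first Johnson subgroups act ergodically on $SU_2$-character varieties.
\newblock {\em J. Differential Geom.}, 95:407--418, 2013.

\bibitem[FS90]{FS}
R. Fintushel and R.~J. Stern.
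\newblock Instanton homology of Seifert fibred homology three spheres.
\newblock {\em Proc. London Math. Soc. (3)}, 61:109--137, 1990.

\bibitem[Gol86]{Goldman}
W.~M. Goldman.
\newblock Invariant functions on Lie groups and Hamiltonian flows of surface group representations.
\newblock {\em Invent. Math.}, 85:263--302, 1986.

\bibitem[GX11]{GX}
W.~M. Goldman and E.~Z. Xia.
\newblock Ergodicity of mapping class group actions on $SU(2)$-character varieties.
\newblock In {\em Geometry, rigidity, and group actions}, pages 591--608. Univ. Chicago Press, 2011.

\bibitem[Hem01]{Hempel}
J. Hempel.
\newblock 3-manifolds as viewed from the curve complex.
\newblock {\em Topology}, 40:631--657, 2001.

\bibitem[Kle74]{Kleiman}
S.~L. Kleiman.
\newblock The transversality of a general translate.
\newblock {\em Compositio Math.}, 28:287--297, 1974.

\bibitem[KM17]{KM}
M. Kapovich and J.~J. Millson.
\newblock On representation varieties of 3-manifold groups.
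\newblock {\em Geom. Topol.}, 21:1931--1968, 2017.

\bibitem[MM00]{MM00}
H.~A. Masur and Y.~N. Minsky.
\newblock Geometry of the complex of curves II: hierarchical structure.
\newblock {\em Geom. Funct. Anal.}, 10:902--974, 2000.

\bibitem[MM04]{MM04}
H.~A. Masur and Y.~N. Minsky.
\newblock Quasiconvexity in the curve complex.
\newblock {\em Contemp. Math.}, 355:309--320, 2004.

\bibitem[MM14]{MaMa}
J. March\'e and G. Maurin.
\newblock Singular intersections of subgroups and character varieties.
\newblock arXiv:1406.2862, 2014.

\bibitem[MR03]{MR}
C. Maclachlan and A.~W. Reid.
\newblock {\em The arithmetic of hyperbolic 3-manifolds}.
\newblock Springer, 2003.

\bibitem[Nas52]{Nash}
J. Nash.
\newblock Real algebraic manifolds.
\newblock {\em Ann. of Math. (2)}, 56:405--421, 1952.

\bibitem[PR20]{PR}
A. Parusi\'nski and G. Rond.
\newblock Algebraic varieties are homeomorphic to varieties defined over number fields.
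\newblock {\em Comment. Math. Helv.}, 95:339--359, 2020.

\bibitem[Tau90]{Taubes}
C.~H. Taubes.
\newblock Casson's invariant and gauge theory.
\newblock {\em J. Differential Geom.}, 31:547--599, 1990.

\bibitem[Wal99]{Wall}
C.~T.~C. Wall.
\newblock {\em Surgery on compact manifolds}.
\newblock Amer. Math. Soc., second edition, 1999.

\end{thebibliography}

\end{document}
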